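\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{blank}[equation]{}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
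\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Flensted-Jensen series for homogeneous spaces]
{Flensted-Jensen series for reductive homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/H$ be a real reductive homogeneous space, not assumed to be symmetric or spherical. We give conditions on lowest $K$-types under which an irreducible unitary representation of $G$ occurs in $L^2(X)$.

We first extend Flensted-Jensen's theorem on discrete series to this setting. If a $\theta$-stable parabolic subalgebra satisfies a linear condition relative to $H$, then each Vogan--Zuckerman module attached to it embeds in $L^2(X)$, with multiplicity at least the dimension of the space of $(K\cap H)$-fixed vectors in its lowest $K$-type. For the discrete series of $G$ the condition is vacuous. We then construct the corresponding continuous series.

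If $X$ is tempered, we show that the Mackey--Higson bijection carries every distinguished representation of the Cartan motion group into the support of the Plancherel measure of $X$. Here no regularity is required of the parameters.

The proofs rest on a lower bound for the integral over $H$ of the heat kernel of a $K$-type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Plancherel support of a reductive homogeneous space}

Let $G$ be a linear real reductive group with Cartan involution $\theta$ and maximal compact subgroup $K$. Let $H$ be a $\theta$-stable reductive subgroup, and put $X=G/H$. Write $\lambda_X$ for the unitary representation of $G$ on $L^2(X)$, and $\supp(\lambda_X)\subset\widehat G$ for the set of irreducible representations weakly contained in it. Those which embed in $\lambda_X$ form the \emph{discrete series} of $X$. To find these two sets is a basic problem of harmonic analysis; see \cite[Problem~3.1]{Kob22}.

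For symmetric spaces, Flensted-Jensen \cite{FJ80} produced discrete series from the spherical representations of the compact space $K/(K\cap H)$. The Plancherel formula was later obtained by Delorme \cite{Del} and by van den Ban and Schlichtkrull \cite{BS}. Recently Afgoustidis, Hochs, Nishikawa and Song \cite{AHNS} deduced from it a description of $\supp(\lambda_X)$ for the symmetric spaces they call well-tempered. For those spaces the multiplicity of a discrete series representation equals the dimension of the space of $(K\cap H)$-fixed vectors in its lowest $K$-type.

Much less is known when $H$ is not symmetric. Discrete series have been constructed for particular families of spaces, by Kobayashi \cite{Kob94,Kob98} through branching laws and by Li \cite{Li} through the theta correspondence. A sufficient condition for their existence was proved for real spherical spaces by Delorme, Knop, Kr\"otz and Schlichtkrull \cite{DKKS}, and in general by Harris and Oshima \cite{HO}. Extending \cite{HW}, the paper \cite{HO} also describes the support asymptotically by means of the moment map. It shows that infinitely many representations of a given shape occur, but does not say which ones. Finally, Benoist and Kobayashi \cite{BK15} have determined when $X$ is \emph{tempered}, that is, when $\lambda_X$ is a tempered representation.

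\subsection{Aims of this paper}

We shall show that one half of the link between $\supp(\lambda_X)$ and the compact space $K/(K\cap H)$ holds for all reductive homogeneous spaces: fixed vectors in a lowest $K$-type force a representation to occur in $L^2(X)$. The statements concern individual representations, and the parameters need not be large. We use no Plancherel formula for $X$.

We do not obtain the whole support in general, and fixed vectors in lowest $K$-types cannot detect all of it (Example~\ref{ex:limit}). For well-tempered symmetric spaces we do obtain all the discrete series and a dense subset of the support.

\subsection{The discrete series}

Write $\fg=\fk\oplus\fp$ for the Cartan decomposition. Let $\fv=\fl^\C\oplus\fu$ be a $\theta$-stable parabolic subalgebra of $\fg^\C$. We say that $\fv$ is \emph{discretely adapted} to $H$ if
\[
\fl\cap\fp\subset\fh
\qquad\text{and}\qquad
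[\fl\cap\fp,\fg^\C]\subset\fh^\C+\fv .
\]
On a symmetric space, a regular element of a compact Cartan subspace defines such a subalgebra. So the existence of $\fv$ takes the place of Flensted-Jensen's rank condition. Proposition~\ref{prop:generic} gives a general source of examples.

To each admissible character $\lambda$ of $\fl$, Vogan and Zuckerman \cite{VZ} attach an irreducible module $A_\fv(\lambda)$, with lowest $K$-type $\tau_\lambda$ (see \S\,\ref{sec:VZ}).

\begin{theorem}[Theorem~\ref{thm:discrete}]\label{intro:discrete}
Let $X=G/H$ be a reductive homogeneous space with $G$ connected, and let $\fv$ be discretely adapted to $H$. For every admissible $\lambda$,
\[
\dim\Hom_G\bigl(A_\fv(\lambda),L^2(X)\bigr)\ \geq\ \dim\tau_\lambda^{K\cap H}.
\]
\end{theorem}

Neither $X$ nor $A_\fv(\lambda)$ is assumed to be tempered. If $\fl\subset\fk$, then $\fv$ is discretely adapted to every $H$, and we obtain the following.

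\begin{corollary}
Let $G$ be connected, and let $\pi$ be a discrete series representation of $G$ with lowest $K$-type $\tau$. For every reductive homogeneous space $G/H$, the multiplicity of $\pi$ in $L^2(G/H)$ is at least $\dim\tau^{K\cap H}$.
\end{corollary}

\subsection{The continuous series}

Let $\nu\in\fp$ be orthogonal to $\fh$. It determines a parabolic subgroup $P=G_\nu N$, where $G_\nu$ is the centralizer of $\nu$, and a unitary character $e^{i\nu}$ of $G_\nu$. Put $K_\nu=K\cap G_\nu$. Let $\fv=\fl^\C\oplus\fu$ now be a $\theta$-stable parabolic subalgebra of $\fg_\nu^\C$, and put $\fs=[\fl,\fl]\cap\fp$. We say that $(\nu,\fv)$ is \emph{adapted} to $H$ if
\begin{equation}\label{eq:adapted}
\fs\subset\fh
\qquad\text{and}\qquad
[\fs,\fg^\C]\subset\fh^\C+\fv+\fn^\C .
\end{equation}
The group $G_\nu$ may be disconnected. Its Vogan--Zuckerman modules $A_\fv(\lambda,\tau)$ depend on a $K_\nu$-type $\tau$ whose restriction to the identity component contains $\tau_\lambda$.

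\begin{theorem}[Theorem~\ref{thm:continuous}]\label{intro:continuous}
Let $X=G/H$ be a reductive homogeneous space, let $(\nu,\fv)$ be adapted to $H$, and let $\lambda$ be admissible. Suppose that $\tau\in\widehat{K_\nu}$ has a $(K_\nu\cap H)$-fixed vector with nonzero component of type $\tau_\lambda$. Then every irreducible constituent of
\[
\Ind_P^G\bigl(A_\fv(\lambda,\tau)\otimes e^{i\nu}\bigr)
\]
lies in $\supp(\lambda_X)$.
\end{theorem}

\subsection{Tempered homogeneous spaces}

When $X$ is tempered we can reach singular parameters as well. By a theorem of Vogan, each $\tau\in\widehat{K_\nu}$ is the lowest $K_\nu$-type of a unique irreducible tempered representation $\pi_\tau$ of $G_\nu$ with real infinitesimal character. For any $\nu\in\fp$, put
\[
\mathbf M(\nu,\tau)=\Ind_P^G(\pi_\tau\otimes e^{i\nu}),
\qquad
\mathbf M_0(\nu,\tau)=\Ind_{K_\nu\ltimes\fp}^{K\ltimes\fp}(\tau\otimes e^{i\nu}).
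\]
When $G$ is the group of real points of a connected reductive group, Afgoustidis \cite{Afg} proved that $\mathbf M_0(\nu,\tau)\mapsto\mathbf M(\nu,\tau)$ is a bijection from the unitary dual of the Cartan motion group $K\ltimes\fp$ to the tempered dual of $G$. This is the Mackey--Higson bijection.

Call $(\nu,\tau)$ \emph{distinguished} if $\nu$ is orthogonal to $\fh$ and $\tau^{K_\nu\cap H}\neq0$. Up to conjugation by $K$, this says that the continuous sections in $\mathbf M_0(\nu,\tau)$ carry a nonzero continuous functional invariant under the motion group of $H$.

\begin{theorem}[Theorem~\ref{thm:tempered}]\label{intro:tempered}
Let $X=G/H$ be a tempered reductive homogeneous space. If $(\nu,\tau)$ is distinguished, then $\mathbf M(\nu,\tau)$ is weakly contained in $\lambda_X$.
\end{theorem}

In particular, $\tau\mapsto\pi_\tau$ embeds the spectrum of $K/(K\cap H)$ in $\supp(\lambda_X)$.

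\subsection{The method}

Each of $A_\fv(\lambda)$ and $\pi_\tau$ is the unique representation that maximizes the Casimir eigenvalue among those containing its lowest $K$-type. In the first case the maximum is over unitary representations, and in the second over tempered ones. It is therefore enough to bound from below the top of the spectrum of the Casimir operator on an isotypic component of $L^2(X)$. This is governed by the growth, for large time, of the integral over $H$ of a heat kernel.

We write that kernel as an integral of positive operators against the explicit heat kernel of the complexified group, and estimate the volume of the part of the integral that matters. The estimate loses only a constant factor, which is what allows us to detect an eigenvalue. A degeneration of $H$ then supplies the continuous parameter.

The reduction to the complex group is an idea of Flensted-Jensen \cite{FJ78,FJ80}. It shows that the lowest $K$-type coefficients of discrete series are positive, a fact used for branching laws by Harris and Li \cite{HL} and generalized by Sun \cite{Sun}. That positivity yields invariant functionals when the coefficients are integrable over $H$, which we cannot assume; heat kernels are always integrable. The large-time behaviour of the heat kernel at the identity, and its relation to Vogan's parameters, was studied by Shen, Song and Tang \cite{SST}. Limits of conjugates of $H$ are used in the study of temperedness in \cite{BK23}.

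\subsection*{Organization of the paper}

Section~\ref{sec:casimir} fixes notation and records the two extremal properties of the Casimir eigenvalue. Section~\ref{sec:heat} proves the formula for the heat kernel, and Section~\ref{sec:periods} estimates its integral over $H$. Section~\ref{sec:levi} reduces the case of a general $\nu$ to a problem on $G_\nu$. Section~\ref{sec:main} proves the three theorems, and Section~\ref{sec:examples} discusses examples.

\section{The Casimir eigenvalue and lowest \texorpdfstring{$K$}{K}-types}\label{sec:casimir}

\subsection{Setup and Notation}

\begin{blank}
Let $G_\C\subset\mathrm{GL}(n,\C)$ be a connected algebraic group, stable under complex conjugation and under the conjugate transpose $g\mapsto g^*$. Let $G$ be an open subgroup of $G_\C\cap\mathrm{GL}(n,\R)$. Put $\theta(g)=(g^*)^{-1}$ for $g\in G$, and
\[
K=G\cap\mathrm O(n),\qquad U=G_\C\cap\mathrm U(n),\qquad K_\C=K\exp(i\fk).
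\]
We extend $\theta$ complex linearly to $\fg^\C$. Identity components are written $G^\circ$, $K^\circ$.

On $\fg^\C$ we use the bilinear form $\langle E,E'\rangle=\tr(EE')$ and the norm $|E|^2=\tr(EE^*)$. The form is positive definite on the space $\fe=i\fk\oplus\fp$ of Hermitian elements, and we use it to identify weights with elements of $\fe$. Inner products in Hilbert spaces are written $(\cdot,\cdot)$ and are linear in the first variable. Induction is unitary induction, and $\prec$ denotes weak containment.
\end{blank}

\begin{blank}
A \emph{reductive homogeneous space} is a quotient $X=G/H$ by a closed subgroup such that $H=(K\cap H)\exp(\fp\cap\fh)$. We write $\fq$ for the orthogonal complement of $\fh$ in $\fg$. For $\nu\in\fp$, the centralizer $G_\nu$ and its subgroup $H_\nu=H\cap G_\nu$ satisfy the same hypotheses as $G$ and $H$.
\end{blank}

\begin{blank}
If an element $Z$ acts on a finite-dimensional space $V$ with real eigenvalues $z_j$, we put, as in \cite{BK15},
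\[
r_V(Z)=\tfrac12\sum_j|z_j| .
\]
This is additive in exact sequences. For $Z\in\fe$, real spaces such as $\fk$ and $\fp$ are understood to be complexified.
\end{blank}

\begin{blank}
Let $(Z_j)$ be an orthonormal basis of $\fe$, let $\rho$ be a half-sum of positive roots of $\fg^\C$, and put
\[
\square=\sum_jZ_j^2+|\rho|^2 .
\]
This shifted Casimir element acts on $\pi\in\widehat G$ by a real scalar $c(\pi)$. If $\pi$ has infinitesimal character $\Lambda$, then $c(\pi)=\langle\Lambda,\Lambda\rangle$.
\end{blank}

\subsection{Tempered representations}

Let $\tau\in\widehat K$. Let $\ft$ be a Cartan subalgebra of $\fk$, let $\rho_c$ be a half-sum of positive roots of $\fk$, and let $\mu$ be a highest weight of $\tau$. Extend $\ft$ to a Cartan subalgebra of $\fg$, and choose a $\theta$-stable positive system for which $\mu+2\rho_c$ is dominant. Vogan \cite[Proposition~5.3.3]{Vog81} attaches to these data a dominant weight $\lambda_\tau\in i\ft$. It differs from $\mu+2\rho_c-\rho$ by a combination of roots orthogonal to $\lambda_\tau$. On dominant elements of $i\ft$ we have $r_\fk-r_\fp=4\rho_c-2\rho$. Hence
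\begin{equation}\label{eq:vogan}
2\mu(\lambda_\tau)+r_\fk(\lambda_\tau)-r_\fp(\lambda_\tau)=2|\lambda_\tau|^2 .
\end{equation}
Let $\pi_\tau$ be the unique irreducible tempered representation with real infinitesimal character and lowest $K$-type $\tau$ (\cite{Vog81}; see \cite[Theorem~1.2]{Vog07}).

\begin{lemma}[Vogan]\label{lem:vogan}
If $\pi\in\widehat G$ is tempered and contains $\tau$, then $c(\pi)\le|\lambda_\tau|^2$. Equality implies $\pi\cong\pi_\tau$.
\end{lemma}

\begin{proof}
The representation $\pi$ is a summand of a standard representation with discrete parameter $\lambda'$ and imaginary continuous parameter $i\nu'$, and $c(\pi)=|\lambda'|^2-|\nu'|^2$. By \cite[\S\S\,5.4 and 6.5]{Vog81}, every $K$-type $\tau$ of that standard representation satisfies $|\lambda_\tau|\ge|\lambda'|$, with equality only if $\tau$ is a lowest $K$-type.
\end{proof}

We shall also use the following standard fact.

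\begin{lemma}\label{lem:descent}
Let $P=G_\nu N$ be a parabolic subgroup and let $\sigma\in\widehat{G_\nu}$. If $\Ind_P^G\sigma$ is tempered, then so is $\sigma$.
\end{lemma}

\begin{proof}
By Casselman's criterion \cite{CM}, an irreducible unitary representation is tempered if and only if the following holds. Whenever its Harish-Chandra module embeds in a minimal principal series $\Ind_{P_0}^G(\delta\otimes e^\zeta)$, the real part of $\zeta$ is a nonnegative combination of the simple roots of $P_0$.

Take $P_0\subset P$, and suppose that $\sigma$ embeds in the principal series of $G_\nu$ with parameters $(\delta,\zeta)$. Since $\sigma$ has a unitary central character, $\operatorname{Re}\zeta$ is a combination of the simple roots of $G_\nu$. By induction in stages, $\Ind_P^G\sigma$ embeds in $\Ind_{P_0}^G(\delta\otimes e^\zeta)$. So the coefficients are nonnegative.
\end{proof}

\subsection{Vogan--Zuckerman modules}\label{sec:VZ}

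A \emph{$\theta$-stable parabolic subalgebra} $\fv=\fl^\C\oplus\fu$ is the sum of the zero and the positive eigenspaces of an element of $i\fk$ acting on $\fg^\C$. Let $L\subset G$ be the connected subgroup with Lie algebra $\fl$. We call a character $\lambda$ of $\fl$ \emph{admissible} if it is the differential of a unitary character of $L$, vanishes on $\fl\cap\fp$, and satisfies $\langle\lambda,\alpha\rangle\ge0$ for the roots $\alpha$ of $\fu$. Define a character of $\fl\cap\fk$ by
\begin{equation}\label{eq:mu}
\mu=\lambda+\tr_{\fu\cap\fp^\C},
\end{equation}
where $\tr_V$ is the trace of the action on $V$. Let $\tau_\lambda$ be the $K^\circ$-type with highest weight $\mu$. Its highest weight line is stable under $\fv\cap\fk^\C$.

The module $A_\fv(\lambda)$ of \cite{VZ} is an irreducible representation of $G^\circ$, unitary by \cite{Vog84}. Its unique lowest $K^\circ$-type is $\tau_\lambda$, which occurs once. Its infinitesimal character is
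\[
\Lambda=\lambda+\rho .
\]
Here we may use any Cartan subalgebra of $\fl$ and any positive system containing the roots of $\fu$. In each case $\Lambda$ is dominant and regular.

\begin{lemma}\label{lem:VZ}
Let $\tau\in\widehat K$ contain $\tau_\lambda$. Every $\pi\in\widehat G$ containing $\tau$ satisfies $c(\pi)\le|\Lambda|^2$, and equality holds for exactly one such $\pi$. Its restriction to $G^\circ$ is a sum of $K$-conjugates of $A_\fv(\lambda)$.
\end{lemma}

We denote this representation by $A_\fv(\lambda,\tau)$.

\begin{proof}
Suppose first that $G$ is connected. The compact part of the centre acts on $\pi$ as it does on $\tau$. The split part contributes a term to $c(\pi)$ which is negative unless it acts trivially. So we may assume that $G$ is semisimple.

Take a maximally compact Cartan subalgebra of $\fl$ and a $\theta$-stable positive system $\Delta(\fu)\cup\Delta^+(\fl)$. Write $\rho=\rho_c+\rho_n$. Let $w_0$ be the longest element of the Weyl group of $\fl\cap\fk$, and define $\rho_n'$ in the same way from $\Delta(\fu)\cup-w_0\Delta^+(\fl)$. The spin module $S$ of $\fp$ has a summand of lowest weight $-\rho_n'$, and
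\[
\mu-\rho_n'=w_0(\lambda+\rho_n).
\]
By \cite{PRV}, the $\fk$-module of highest weight $\lambda+\rho_n$ occurs in $\tau\otimes S$. Parthasarathy's Dirac inequality \cite{Par} now gives $c(\pi)\le|\lambda+\rho_n+\rho_c|^2=|\Lambda|^2$. If equality holds, this $\fk$-module lies in the Dirac cohomology of $\pi$. By the theorem of Huang and Pand\v zi\'c \cite{HP}, $\pi$ then has infinitesimal character $\Lambda$. An irreducible unitary representation with this infinitesimal character which contains $\tau_\lambda$ is $A_\fv(\lambda)$, by \cite[Proposition~6.1]{VZ}.

In general, $\pi|_{G^\circ}$ is a finite sum of $K$-conjugates of an irreducible representation containing $\tau_\lambda$. This gives the inequality and the last assertion. Equality holds for a suitable summand of $\Ind_{G^\circ}^GA_\fv(\lambda)$.

Suppose that equality holds for $\pi$ and $\pi'$. Let $E\subset\pi$ and $E'\subset\pi'$ be the sums of the $K^\circ$-isotypic components whose type is $K$-conjugate to $\tau_\lambda$. By the connected case, each conjugate of $A_\fv(\lambda)$ contains exactly one such type, contains it once, and is determined by it. So restriction is a bijection
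\[
\Hom_{G^\circ}(\pi,\pi')\longrightarrow\Hom_{K^\circ}(E,E').
\]
Taking $K$-invariants gives $\Hom_G(\pi,\pi')\cong\Hom_K(E,E')$. This is nonzero because $E$ and $E'$ both contain $\tau$.
\end{proof}

\section{The heat kernel of a \texorpdfstring{$K$}{K}-type}\label{sec:heat}

Throughout this section and the next, $\tau$ is an irreducible unitary representation of $K$ on a space $E_\tau$. We extend it holomorphically to $K_\C$, so that $\tau(k^*)=\tau(k)^*$.

\subsection{Definition}

Let $\Delta$ be the sum of the squares of a basis of $\fg$ which is orthonormal for $|\cdot|$. Let $p_t$ be its heat kernel, extended by zero outside $G^\circ$. We recall its properties from \cite[\S\,8]{Nel} and \cite[\S\,2]{BM}. It is a smooth probability density which decays faster than any exponential of the distance. It is invariant under inversion and under conjugation by $K$, and $p_s*p_t=p_{s+t}$. In every unitary representation, $p_t$ acts as $e^{t\Delta}$.

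The difference $\square-\Delta$ is an affine function of the Casimir element of $K$. Let $a$ be the scalar by which it acts on $\tau$, and put
\[
\Phi_t(g)=e^{at}\int_K\tau(k)\,p_t(k^{-1}g)\,dk\ \in\End(E_\tau),
\]
where $K$ has measure one. This function is \emph{$\tau$-spherical}, meaning that
\[
\Phi_t(k_1gk_2)=\tau(k_1)\Phi_t(g)\tau(k_2)\qquad(k_1,k_2\in K).
\]

\subsection{Reduction to the complex group}

Give $\mathcal S=G_\C/U$ the invariant metric defined by $\langle\cdot,\cdot\rangle$ on $\fe$, and let $\Delta_{\mathcal S}$ be its Laplacian. Let $q_t$ be the heat kernel of $\frac14\Delta_{\mathcal S}+|\rho|^2$. We regard it as a $U$-bi-invariant function on $G_\C$; it is invariant under inversion. For $W$ in a maximal abelian subspace of $\fe$ we have, by \cite{Gan},
\begin{equation}\label{eq:q}
q_t(e^W)=(\pi t)^{-\frac12\dim\fg}\,e^{-|W|^2/t}\prod_{\alpha>0}\frac{\alpha(W)}{\sinh\alpha(W)} .
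\end{equation}
The product is over the positive roots of $\fg^\C$.

\begin{proposition}\label{prop:heat}
For a suitable Haar measure on $K_\C$, and for all $t>0$ and $Y\in\fp$,
\[
\Phi_t(e^{2Y})=\int_{K_\C}\tau(k)\tau(k)^*\,q_t(k^{-1}e^Y)\,dk .
\]
\end{proposition}

\begin{proof}
The orbit $K_\C/K$ is a closed totally geodesic submanifold of the nonpositively curved space $\mathcal S$, with normal space $\fp$ at the base point. So $(k,Y)\mapsto ke^YU$ is a diffeomorphism $K_\C\times_K\fp\to\mathcal S$. To a smooth $\tau$-spherical function $f$ on $G$ we attach the smooth function on $\mathcal S$ given by
\[
\widetilde f(ke^YU)=\tau(k)f(e^{2Y})\tau(k)^* .
\]
We claim that
\begin{equation}\label{eq:intertwine}
\widetilde{\square f}=\bigl(\tfrac14\Delta_{\mathcal S}+|\rho|^2\bigr)\widetilde f .
\end{equation}
Polynomials in the matrix entries are dense in $C^\infty(G)$. Averaging over $K\times K$, we may therefore assume that $f$ is a polynomial. It then extends holomorphically to $G_\C$, equivariantly for $K_\C\times K_\C$, and $\widetilde f(gU)=f(gg^*)$. Hence
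\[
\Delta_{\mathcal S}\widetilde f(gU)=\sum_j\frac{d^2}{ds^2}\Big|_{s=0}f(ge^{2sZ_j}g^*).
\]
Since $\sum Z_j^2$ is invariant under $\Ad(G_\C)$, this proves \eqref{eq:intertwine}.

Now let $f$ have compact support, and put $u_t=e^{at}f*p_t$. This is a $\tau$-spherical solution of $\partial_tu=\square u$ with initial value $f$, and it is bounded on bounded time intervals. By \eqref{eq:intertwine}, $\widetilde u_t$ solves the heat equation for $\frac14\Delta_{\mathcal S}+|\rho|^2$. It grows at most exponentially on $\mathcal S$, because $kU$ is no farther from the base point than $ke^YU$. The function $\widetilde f*q_t$ is another solution with the same initial value and the same kind of growth. Since $\mathcal S$ has at most exponential volume growth, such solutions are unique \cite[Theorem~11.9]{Gri}. Thus $\widetilde u_t=\widetilde f*q_t$.

Finally, take $f(ke^Y)=\chi(Y)\tau(k)$, where $\chi\in C_c^\infty(\fp)$ is nonnegative, $K$-invariant and of integral one. Let the support of $\chi$ shrink to $0$. In the coordinates $(k,Y)$, the invariant measures on $G$ and on $\mathcal S$ both have the form $j(Y)\,dk\,dY$ with $j$ continuous and positive. So $u_t(e^{2Y})$ and $\widetilde f*q_t(e^YU)$ converge to positive constant multiples of the two sides of the formula. For the second limit, dominated convergence applies by \eqref{eq:q}.
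\end{proof}

\section{Periods of the heat kernel}\label{sec:periods}

\subsection{The spectral meaning of the period}

For use in Section~\ref{sec:levi}, we work with a class of representations slightly larger than that of the $\lambda_X$.

\begin{definition}
A \emph{positive datum} for $H$ is a triple $(\omega,\phi,V)$ such that:
\begin{enumerate}[(1)]
\item $\omega$ is a unitary representation of $H$, and $\phi$ is a $(K\cap H)$-fixed vector in it;
\item $V$ is a representation of $H$ on a finite-dimensional Euclidean space, on which $\fp\cap\fh$ acts by symmetric operators;
\item there is $\varepsilon_0>0$ such that the coefficient $w(h)=(\omega(h)\phi,\phi)$ satisfies $w(e^Y)\ge\varepsilon_0e^{-r_V(Y)}$ for all $Y\in\fp\cap\fh$.
\end{enumerate}
We attach to it the representation $\Pi=\Ind_H^G\omega$ and the function
\[
\beta=2r_\fh-r_\fg-2r_V\qquad\text{on }\fp\cap\fh .
\]
\end{definition}

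The \emph{trivial datum} has $\omega=1$ and $V=0$; it gives $\Pi=\lambda_X$. Fix a positive datum. For $v\in E_\tau^{K\cap H}$ we define the period
\[
I_v(t)=\int_H(v,\Phi_t(h)v)\,w(h)\,dh .
\]

\begin{lemma}\label{lem:spectral}
Let $\gamma\in\R$.
\begin{enumerate}[(a)]
\item Suppose that $\liminf_{t\to\infty}t^{-1}\log I_v(t)\ge\gamma$ for some $v$. Then some irreducible $\pi\prec\Pi$ contains $\tau$ and has $c(\pi)\ge\gamma$.
\item Suppose that $\liminf_{t\to\infty}e^{-\gamma t}I_v(t)>0$ for every nonzero $v\in E_\tau^{K\cap H}$. Suppose also that there is exactly one $\pi\in\widehat G$ which contains $\tau$ and has $c(\pi)\ge\gamma$, that $c(\pi)=\gamma$, and that $\tau$ occurs once in $\pi$. Then
\[
\dim\Hom_G(\pi,\Pi)\ge\dim E_\tau^{K\cap H}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a continuous function $f$ on $G$ which decays faster than any exponential, put $[f](g)=\int_Hf(gh)\omega(h)\phi\,dh$. Unfolding the integral over $G/H$ gives
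\[
\|[f]\|^2=\int_H(f^**f)(h)\,w(h)\,dh<\infty .
\]
So $[f]$ is a vector of $\Pi$. Define $T_t^v\in\Hom_K(\tau,\Pi)$ by $T_t^vu=[(u,\Phi_t(\cdot)v)]$. It depends conjugate-linearly on $v$. The Schur orthogonality relations and the semigroup law give
\begin{equation}\label{eq:norm}
\|T_t^vv\|^2=\frac{\|v\|^2}{\dim E_\tau}\,I_v(2t).
\end{equation}

Let $b\in L^1(G)$ be the convolution of $e^ap_1$ with the central idempotent of $K$ attached to $\tau$. On any $\pi\in\widehat G$, it acts as $e^{c(\pi)}$ times the projection onto the $\tau$-isotypic component. Also $\Pi(b)^mT_1^v=T_{m+1}^v$ for integers $m\ge0$.

In case (a), it follows from \eqref{eq:norm} that $\|\Pi(b)\|\ge e^\gamma$. The norm of an element of the $C^*$-algebra $\Pi(C^*(G))$ is attained in an irreducible representation \cite[3.3.6]{Dix}. This proves (a).

In case (b), decompose $\Pi$ as a direct integral of irreducible representations. We see that $e^{-\gamma m}\Pi(b)^m$ converges strongly to the projection $Q$ onto the $\tau$-isotypic part of the $\pi$-isotypic subspace of $\Pi$. By \eqref{eq:norm}, $QT_1^vv\ne0$ whenever $v\neq0$. So $v\mapsto QT_1^v$ is a conjugate-linear injection of $E_\tau^{K\cap H}$ into $\Hom_K(\tau,\operatorname{im}Q)\cong\Hom_G(\pi,\Pi)$.
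\end{proof}

\subsection{A volume estimate}

We write $\gtrsim$ for an inequality up to a positive constant which does not depend on the variables $x$, $Y$, $W$, $t$. For $Z\in\fe$ and $\varepsilon>0$, put
\[
D_\varepsilon(Z)=\{E\in\fk^\C:|e^{\ad Z}E|<\varepsilon\}.
\]

\begin{lemma}\label{lem:volume}
Fix a sufficiently small $\varepsilon>0$. Let $x\in i\fk$ and $Y\in\fp$ commute. Then $D_\varepsilon(Y)\subset D_\varepsilon(0)$, and the open subset
\[
C(x,Y)=\exp\bigl(D_\varepsilon(Y)\bigr)\,e^x\exp\bigl(D_\varepsilon(0)\bigr)
\]
of $K_\C$ satisfies
\[
\vol C(x,Y)\gtrsim\exp\bigl(r_\fg(x+Y)+r_\fk(x)-r_\fp(x)-r_\fg(Y)\bigr).
\]
\end{lemma}

\begin{proof}
The self-adjoint operators $\ad x$ and $(\ad Y)^2$ commute and preserve $\fk^\C$. Let $(E_j)$ be an orthonormal basis of $\fk^\C$ in which they have eigenvalues $x_j$ and $y_j^2$, with $y_j\ge0$. Odd powers of $\ad Y$ map $\fk^\C$ into its orthogonal complement. So for $E=\sum z_jE_j$,
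\begin{equation}\label{eq:ellipsoids}
|e^{\ad Y}E|^2=\sum_j\cosh(2y_j)|z_j|^2,
\qquad
|e^{-\ad x}E|^2=\sum_je^{-2x_j}|z_j|^2 .
\end{equation}
This proves the first assertion.

Put $B_1=\exp D_\varepsilon(Y)$ and $B_2=e^x\exp(D_\varepsilon(0))e^{-x}$, so that $C(x,Y)=B_1B_2e^x$. Both sets are stable under inversion, and $K_\C$ is unimodular. The convolution of their indicator functions vanishes outside $B_1B_2$. Its value at $k$ is $\vol(B_1\cap kB_2)$, which is at most $\vol(B_1^2\cap B_2^2)$. Integrating, we get
\[
\vol C(x,Y)\ \ge\ \frac{\vol(B_1)\vol(B_2)}{\vol(B_1^2\cap B_2^2)} .
\]

Let $k\in B_1^2\cap B_2^2$. Since $\varepsilon$ is small, $k=\exp E$ with $E\in D_{3\varepsilon}(0)$. Likewise $e^Yke^{-Y}$ and $e^{-x}ke^x$ are exponentials of elements of norm less than $3\varepsilon$. The exponential map is injective on matrices of spectral radius less than $\pi$, so these elements are $e^{\ad Y}E$ and $e^{-\ad x}E$. Thus
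\[
B_1^2\cap B_2^2\subset\exp\bigl(D_{3\varepsilon}(Y)\cap D_{3\varepsilon}(-x)\bigr).
\]
On $D_{3\varepsilon}(0)$, Haar measure is comparable to Lebesgue measure, and $\vol(B_2)$ does not depend on $x$. So \eqref{eq:ellipsoids} gives
\[
\vol C(x,Y)\gtrsim\prod_j\frac{e^{-2y_j}}{\min(e^{-2y_j},e^{2x_j})}
=\exp\Bigl(2\sum_j\max(-x_j-y_j,0)\Bigr).
\]
Complex conjugation shows that the family $(x_j,y_j)$ is symmetric under $x_j\mapsto-x_j$. The last exponent therefore equals $M_\fk-\sum_jy_j$, where
\[
M_\fk=\sum_j\max(|x_j|,y_j).
\]

Define $M_\fp$ in the same way, using $\fp^\C$ in place of $\fk^\C$. The operator $\ad Y$ pairs off the eigenvectors with $y_j\ne0$ in $\fk^\C$ and in $\fp^\C$. On the span of such a pair, $\ad(x+Y)$ has eigenvalues $x_j\pm y_j$, and $|x_j+y_j|+|x_j-y_j|=2\max(|x_j|,y_j)$. Hence
\[
\sum_jy_j=r_\fg(Y),\qquad
\frac{M_\fk+M_\fp}2=r_\fg(x+Y),\qquad
\frac{M_\fk-M_\fp}2=r_\fk(x)-r_\fp(x).
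\]
These identities give the stated exponent.
\end{proof}

\subsection{The lower bound}

Let $\ft\oplus\fa$ be a Cartan subalgebra of $\fg$ with $\ft\subset\fk$ and $\fa\subset\fp$. Then $\fc=i\ft\oplus\fa$ is maximal abelian in $\fe$. Fix a closed Weyl chamber $\fc^+$ in it. Let $v\in E_\tau^{K\cap H}$, and let $\mu$ be a weight of $\ft$ for which $v$ has a nonzero component. For $W=x+Y$ with $x\in i\ft$ and $Y\in\fa\cap\fh$, put
\begin{equation}\label{eq:psi}
\psi(W)=2\mu(x)+r_\fk(x)-r_\fp(x)+\beta(Y).
\end{equation}

\begin{proposition}\label{prop:lower}
Let $\Lambda\in\fc^+$ have its $\fa$-component in $\fh$.
\begin{enumerate}[(a)]
\item We have $\liminf_{t\to\infty}t^{-1}\log I_v(t)\ge\psi(\Lambda)-|\Lambda|^2$.
\item Suppose that $\fa\subset\fh$, that $\Lambda$ is regular, and that $\psi(W)\ge2\langle\Lambda,W\rangle$ for all $W\in\fc^+$. Then $I_v(t)\gtrsim e^{t|\Lambda|^2}$ for large $t$.
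\end{enumerate}
\end{proposition}

\begin{proof}
Let $\kappa\colon G_\C\to\fc^+$ be the Cartan projection, defined by $g\in Ue^{\kappa(g)}U$. It satisfies $|\kappa(g_1gg_2)-\kappa(g)|\le|\kappa(g_1)|+|\kappa(g_2)|$.

Let $\fa_H$ be a maximal abelian subspace of $\fp\cap\fh$ containing $\fa\cap\fh$. The integrand of $I_v(t)$ is bi-invariant under $K\cap H$. So $I_v(t)$ is an integral over $\fa_H$ against the density $J(Y)=\prod|\sinh\alpha(Y)|$, where $\alpha$ runs through the positive roots of $(\fh,\fa_H)$ with multiplicity. We write the variable of integration as $-2Y$ and apply Proposition~\ref{prop:heat}. This gives
\[
I_v(t)=\int_{\fa_H}\int_{K_\C}q_t(e^Yk)\,\|\tau(k)^*v\|^2\,w(e^{2Y})J(2Y)\,dk\,dY .
\]
Thus $I_v(t)=\int_{\fc^+}q_t(e^W)\,dm(W)$, where $m$ is the image under $(Y,k)\mapsto\kappa(e^Yk)$ of a positive measure that does not depend on $t$.

We claim that there is $R>0$ such that, for every $W=x+Y\in\fc^+$ with $Y\in\fh$, the ball $B(W,R)$ satisfies
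\begin{equation}\label{eq:mass}
m\bigl(B(W,R)\bigr)\gtrsim e^{r_\fg(W)+\psi(W)} .
\end{equation}
Consider the pairs $(Y',k)$ with $Y'\in\fa_H$, $|Y'-Y|\le1$ and $k\in C(x,Y)$. Write $k=k_1e^xk_2$ as in Lemma~\ref{lem:volume}. Then
\[
e^{Y'}k=e^{Y'-Y}\,(e^Yk_1e^{-Y})\,e^W\,k_2 ,
\]
and all factors other than $e^W$ lie in a fixed compact set. So $\kappa(e^{Y'}k)$ lies in $B(W,R)$ for a fixed $R$. Both $k_1$ and $k_2$ belong to $\exp D_\varepsilon(0)$. If $\varepsilon$ is small enough, the component of weight $\mu$ of $\tau(k_1)^*v$ has at least half the norm of that of $v$. Therefore
\[
\|\tau(k)^*v\|^2=\|\tau(k_2)^*\tau(e^x)\tau(k_1)^*v\|^2\gtrsim e^{2\mu(x)} .
\]
Moreover, a fixed proportion of any unit ball in $\fa_H$ lies at a definite distance from the walls. Hence
\[
\int_{|Y'-Y|\le1}w(e^{2Y'})J(2Y')\,dY'\gtrsim e^{2r_\fh(Y)-2r_V(Y)} .
\]
Multiplying these two bounds by the one in Lemma~\ref{lem:volume} proves \eqref{eq:mass}.

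For (a), take $W=t\Lambda$. We have $s/\sinh s\ge e^{-|s|}$, and $\sum_{\alpha>0}\alpha=r_\fg$ on $\fc^+$. So \eqref{eq:q} shows that on $B(t\Lambda,R)$, for $t\ge1$,
\[
q_t\gtrsim t^{-\frac12\dim\fg}\,e^{-t|\Lambda|^2-t\,r_\fg(\Lambda)} .
\]
Since $\psi$ is positively homogeneous, (a) follows from \eqref{eq:mass}.

For (b), let $\ell=\dim\fc$, so that there are $\frac12(\dim\fg-\ell)$ positive roots. For large $t$, choose $\gtrsim t^{\ell/2}$ points $W$ with $|W-t\Lambda|\le\sqrt t$ such that the balls $B(W,R)$ are disjoint. Since $\Lambda$ is regular, these balls lie in $\fc^+$, and each positive root is $\gtrsim t$ on them. By \eqref{eq:q}, on $B(W,R)$ we have
\[
q_t\gtrsim t^{-\ell/2}\,e^{-|W|^2/t-r_\fg(W)} .
\]
By \eqref{eq:mass} and the hypothesis on $\psi$, the contribution of each ball to $I_v(t)$ is
\[
\gtrsim t^{-\ell/2}e^{2\langle\Lambda,W\rangle-|W|^2/t}
=t^{-\ell/2}e^{t|\Lambda|^2-|W-t\Lambda|^2/t}
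\gtrsim t^{-\ell/2}e^{t|\Lambda|^2}.
\]
Summing over the balls proves (b).
\end{proof}

\section{Passage to a Levi subgroup}\label{sec:levi}

Throughout this section $\nu\in\fp\cap\fq$. Put $a_t=e^{t\nu}$. Let $\fn$ be the sum of the positive eigenspaces of $\ad\nu$, and put $N=\exp\fn$ and $P=G_\nu N$. The character $e^{i\nu}$ of $G_\nu$ is given by $ke^Y\mapsto e^{i\langle\nu,Y\rangle}$. It is trivial on $H_\nu$.

\subsection{A degeneration of \texorpdfstring{$H$}{H}}

The closed subgroups of $G$ form a compact metrizable space in the Chabauty topology. Choose $t_j\to+\infty$ such that $a_{t_j}Ha_{-t_j}$ converges to a closed subgroup $H_\infty$, and such that $\Ad(a_{t_j})\fh$ converges in the Grassmannian to a subspace $\fh'$.

\begin{lemma}\label{lem:limit}
We have $H_\nu\subset H_\infty\subset H_\nu N$.
\end{lemma}

\begin{proof}
The first inclusion is clear. Let $o$ be the base point of $G/K$. The orbit $Ho$ is closed and totally geodesic, and the geodesic $a_{-t}o$ meets it orthogonally at $o$. The nearest-point projection onto $Ho$ is $H$-equivariant and does not increase distances. So for $h\in H$ the function
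\[
\delta_h(t)=d(ha_{-t}o,a_{-t}o)=d(a_tha_{-t}o,o)
\]
satisfies $\delta_h(t)\ge\delta_h(0)$ for all $t$.

Let $g\in H_\infty$, and write $g=\lim a_{t_j}h_ja_{-t_j}$ with $h_j\in H$. By the inequality just proved, the sequence $h_j$ is bounded. Passing to a subsequence, we may assume that $h_j\to h\in H$. Write matrices in block form with respect to the eigenspaces of $\nu$, ordered by decreasing eigenvalue. Then $h$ is block lower triangular, $g$ is block upper triangular, and they have the same diagonal blocks.

In particular $\delta_h$ is bounded on $[0,\infty)$. Being convex, it is nonincreasing, and hence constant on $[0,\infty)$. As $\delta_h^2$ is real analytic, $\delta_h$ is constant on $\R$. So $a_tha_{-t}$ is bounded for $t\in\R$, and $h$ is block diagonal. Thus $h\in H_\nu$ and $g\in hN$.
\end{proof}

\subsection{A positive datum for \texorpdfstring{$H_\nu$}{H(nu)}}

\begin{proposition}\label{prop:levi}
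There is a positive datum $(\omega,\phi,V)$ for the subgroup $H_\nu$ of $G_\nu$ with the following properties.
\begin{enumerate}[(a)]
\item Its function $\beta=2r_{\fh_\nu}-r_{\fg_\nu}-2r_V$ satisfies $\beta\ge2r_\fh-r_\fg$ on $\fp\cap\fh_\nu$.
\item If $\sigma\prec\Ind_{H_\nu}^{G_\nu}\omega$, then $\Ind_P^G(\sigma\otimes e^{i\nu})\prec\lambda_X$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:limit}, $H_\infty=H_\nu N_1$ with $N_1=H_\infty\cap N$. Let $\Sigma$ be the representation of $H_\nu N$ on the square-integrable half-densities on $H_\nu N/H_\infty=N/N_1$, and let $\omega=\Sigma|_{H_\nu}$. Let $\phi$ be a nonnegative, continuous, compactly supported half-density which is invariant under $K\cap H_\nu$ and positive at the base point. Let $V$ be the orthogonal complement of $\fn_1$ in $\fn$ for the norm $|\cdot|$. It is stable under $H_\nu$, because $H_\nu$ is stable under transposition.

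The exponential map $V\to N/N_1$ is $H_\nu$-equivariant, and it embeds a small ball $D\subset V$ on which $\phi$ is bounded below. So for $Y\in\fp\cap\fh_\nu$,
\[
(\omega(e^Y)\phi,\phi)\gtrsim\det(e^Y|_V)^{-1/2}\vol(D\cap e^YD)\gtrsim e^{-r_V(Y)} .
\]
Thus $(\omega,\phi,V)$ is a positive datum.

The subspace $\fh'$ lies in the Lie algebra $\fh_\nu\oplus\fn_1$ of $H_\infty$. Since $Y$ commutes with $a_t$, it has the same eigenvalues on $\fh'$ as on $\fh$. So $r_\fh\le r_{\fh_\nu}+r_{\fn_1}$. As $r_\fg=r_{\fg_\nu}+2r_{\fn_1}+2r_V$, this proves (a).

For (b) we use Fell's theorem that induction is continuous in the pair formed by the subgroup and its representation \cite[Theorem~4.2]{Fell}. First, it gives
\[
\Ind_{H_\nu N}^G\Sigma\cong\Ind_{H_\infty}^G1\prec\lambda_X .
\]
Next, $a_t$ normalizes $H_\nu N$, so the representations $\Sigma_t(hn)=\Sigma(h\,a_{-t}na_t)$ all induce to equivalent representations of $G$. As $t\to+\infty$, they converge strongly and locally uniformly to the representation $hn\mapsto\omega(h)$. By Fell's theorem and induction in stages,
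\[
\Ind_P^G\bigl(\Ind_{H_\nu}^{G_\nu}\omega\bigr)\prec\lambda_X .
\]
Finally, $\Ind_{H_\nu}^{G_\nu}\omega$ is equivalent to its twist by $e^{i\nu}$, since that character is trivial on $H_\nu$. Induction preserves weak containment, and (b) follows.
\end{proof}

\section{The Plancherel support of reductive homogeneous spaces}\label{sec:main}

\subsection{Adapted parabolic subalgebras}\label{sec:adapted}

\begin{lemma}\label{lem:moment}
Let $Z\in\fe$ be orthogonal to $\fh$. If $E\in\fh^\C$ lies in the sum of the nonnegative eigenspaces of $\ad Z$, then $[Z,E]=0$.
\end{lemma}

\begin{proof}
Let $E_s$ be the component of $E$ with eigenvalue $s$. Since $E^*\in\fh^\C$, we have $0=\langle Z,[E,E^*]\rangle=\langle[Z,E],E^*\rangle=\sum_ss\,|E_s|^2$.
\end{proof}

In the rest of this subsection, $\nu\in\fp\cap\fq$ and $\fv=\fl^\C\oplus\fu$ is a $\theta$-stable parabolic subalgebra of $\fg_\nu^\C$. We assume that \eqref{eq:adapted} holds, where $\fs$ is either $[\fl,\fl]\cap\fp$ or $\fl\cap\fp$. The second choice, with $\nu=0$, is the discretely adapted case.

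\begin{lemma}\label{lem:adapted}
Let $\fz$ be the centralizer of $\fs$ in $\fk_\nu$. Then:
\begin{enumerate}[(a)]
\item $2r_\fh-r_\fg\ge r_\fl$ on $\fs$;
\item $\fk_\nu^\C=(\fk_\nu\cap\fh)^\C+\fz^\C+(\fv\cap\fk^\C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\fv'=\fv+\fn^\C$, and evaluate all the functions $r$ at $Y\in\fs$. Since $\fv'$ is a parabolic subalgebra of $\fg^\C$ with Levi factor $\fl^\C$, we have $r_{\fv'}=\frac12(r_\fg+r_\fl)$. The subspace $[Y,\fl]$ lies in $\fs+[\fs,\fs]\subset\fh$, so $r_{\fh^\C\cap\fv'}\ge r_\fl$. By \eqref{eq:adapted}, $Y$ acts trivially on $\fg^\C/(\fh^\C+\fv')$. Therefore
\[
r_\fg=r_\fh+r_{\fv'}-r_{\fh^\C\cap\fv'}\le r_\fh+\tfrac12(r_\fg-r_\fl),
\]
which is (a).

Since $\fs$ acts by self-adjoint operators, $\fg_\nu^\C$ is the sum of $[\fs,\fg_\nu^\C]$ and the centralizer of $\fs$. By \eqref{eq:adapted}, an element of $[\fs,\fg_\nu^\C]$ can be written $E_1+E_2+E_3$ with $E_1\in\fh^\C$, $E_2\in\fv$ and $E_3\in\fn^\C$. Lemma~\ref{lem:moment}, with $Z=\nu$, shows that $E_1\in\fh_\nu^\C$. Hence $E_3=0$. So $\fg_\nu^\C$ is the sum of $\fh_\nu^\C$, $\fv$ and the centralizer of $\fs$. All three are $\theta$-stable, and (b) follows.
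\end{proof}

\begin{lemma}\label{lem:linear}
Let $\lambda$ be admissible. Let $\tau\in\widehat{K_\nu}$, and let $v\in E_\tau^{K_\nu\cap H}$ have a nonzero component of type $\tau_\lambda$. Consider a positive datum for $H_\nu\subset G_\nu$ with $\beta\ge2r_\fh-r_\fg$. Then one can choose the data $\ft\oplus\fa$, $\fc^+$ and $\mu$ of \eqref{eq:psi}, for the group $G_\nu$, so that:
\begin{enumerate}[(1)]
\item the infinitesimal character $\Lambda$ of $A_\fv(\lambda)$ is a regular element of $\fc^+$ whose $\fa$-component lies in $\fs$;
\item $\psi(W)\ge2\langle\Lambda,W\rangle$ for all $W=x+Y\in\fc^+$ with $Y\in\fs$;
\item $\fa\subset\fs$ if $\fs=\fl\cap\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a highest weight vector $e$ of a copy of $\tau_\lambda$ in $E_\tau$ such that $v$ is not orthogonal to $U(\fk_\nu^\C)e$. By Lemma~\ref{lem:adapted}(b) and the Poincar\'e--Birkhoff--Witt theorem,
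\[
U(\fk_\nu^\C)e=U\bigl((\fk_\nu\cap\fh)^\C\bigr)\,U(\fz^\C)\,e .
\]
As $v$ is annihilated by $\fk_\nu\cap\fh$, it is not orthogonal to $U(\fz^\C)e$. So $(v,\tau(z)e)\neq0$ for some $z\in\exp\fz$. Conjugating $\fv$, $\lambda$ and $e$ by $z$ changes neither $A_\fv(\lambda)$, nor $\fs$, nor the function $r_\fl$ on $\fs$. From now on we use only Lemma~\ref{lem:adapted}(a), so we may assume that $(v,e)\ne0$.

Let $\fa$ be maximal abelian in $\fl\cap\fp$; this gives (3). Let $\fm$ be its centralizer in $\fl\cap\fk$, and let $\ft$ be a Cartan subalgebra of $\fm$. Then $v$ has a nonzero component whose $\ft$-weight is the restriction of the character $\mu$ in \eqref{eq:mu}. Choose a positive system for $\fl$ compatible with a positive system of restricted roots, with half-sum $\rho_L$. Adjoin the roots of $\fu$, and let $\fc^+$ be the resulting chamber. Then
\[
\Lambda=\lambda+\tfrac12\tr_\fu+\rho_L
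\]
is dominant and regular. The first two terms vanish on $\fa$, the second because $\fu$ is $\theta$-stable. This gives (1).

Let $W=x+Y\in\fc^+$. The roots of $\fu$ are permuted by $\theta$, so they are nonnegative on $x=\frac12(W+\theta W)$. Also $(\fl\cap\fk)/\fm\cong(\fl\cap\fp)/\fa$ as $\ft$-modules. Hence
\[
r_{\fk_\nu}(x)-r_{\fp\cap\fg_\nu}(x)=\tr_{\fu\cap\fk^\C}(x)-\tr_{\fu\cap\fp^\C}(x)+r_\fm(x).
\]
The positive roots of $\fm$ are nonnegative on $x$ and vanish on $Y$. The other positive roots of $\fl$ are permuted by $-\theta$, so they are nonnegative on $Y$ and their sum vanishes on $x$. Thus $r_\fm(x)+r_\fl(Y)=2\rho_L(W)$. If $Y\in\fs$, then $\beta(Y)\ge r_\fl(Y)$ by Lemma~\ref{lem:adapted}(a). Adding up, we find
\[
\psi(W)\ge2\lambda(x)+\tr_\fu(x)+2\rho_L(W)=2\langle\Lambda,W\rangle .\qedhere
\]
\end{proof}

\subsection{The discrete and the continuous series}

\begin{theorem}\label{thm:discrete}
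Let $G$ be connected, let $\fv$ be discretely adapted to $H$, and let $\lambda$ be admissible. The multiplicity of $A_\fv(\lambda)$ in $L^2(X)$ is at least $\dim\tau_\lambda^{K\cap H}$.
\end{theorem}

\begin{proof}
Take $\nu=0$, $\fs=\fl\cap\fp$, $\tau=\tau_\lambda$ and the trivial datum. For each nonzero $v\in E_\tau^{K\cap H}$, Lemma~\ref{lem:linear} provides the hypotheses of Proposition~\ref{prop:lower}(b). So $I_v(t)\gtrsim e^{t|\Lambda|^2}$ for large $t$. By Lemma~\ref{lem:VZ}, we may now apply Lemma~\ref{lem:spectral}(b) with $\gamma=|\Lambda|^2$ and $\pi=A_\fv(\lambda)$.
\end{proof}

\begin{theorem}\label{thm:continuous}
Let $(\nu,\fv)$ be adapted to $H$, and let $\lambda$ be admissible. If $\tau\in\widehat{K_\nu}$ has a $(K_\nu\cap H)$-fixed vector $v$ with nonzero component of type $\tau_\lambda$, then
\[
\Ind_P^G\bigl(A_\fv(\lambda,\tau)\otimes e^{i\nu}\bigr)\prec\lambda_X .
\]
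\end{theorem}

\begin{proof}
We work in $G_\nu$, with the datum of Proposition~\ref{prop:levi} and with $\fs=[\fl,\fl]\cap\fp$. Lemma~\ref{lem:linear} gives $\psi(\Lambda)\ge2|\Lambda|^2$. By Proposition~\ref{prop:lower}(a) and Lemma~\ref{lem:spectral}(a), some irreducible $\sigma\prec\Ind_{H_\nu}^{G_\nu}\omega$ contains $\tau$ and has $c(\sigma)\ge|\Lambda|^2$. By Lemma~\ref{lem:VZ}, $\sigma\cong A_\fv(\lambda,\tau)$. The result follows from Proposition~\ref{prop:levi}(b).
\end{proof}

\subsection{Tempered homogeneous spaces}

\begin{theorem}\label{thm:tempered}
If $X$ is tempered and $(\nu,\tau)$ is distinguished, then $\mathbf M(\nu,\tau)\prec\lambda_X$.
\end{theorem}

\begin{proof}
We again work in $G_\nu$, with the datum of Proposition~\ref{prop:levi}. Let $v$ be a nonzero $(K_\nu\cap H)$-fixed vector of $\tau$. The $K_\nu$-translates of a highest weight vector span $E_\tau$. So we can choose a Cartan subalgebra $\ft$ of $\fk_\nu$ and a positive system such that $v$ has a nonzero component of a highest weight $\mu$.

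Extend $\ft$ to a Cartan subalgebra of $\fg_\nu$, and take $\Lambda=\lambda_\tau\in i\ft$. By \eqref{eq:vogan}, $\psi(\Lambda)=2|\lambda_\tau|^2$. By Proposition~\ref{prop:lower}(a) and Lemma~\ref{lem:spectral}(a), some irreducible $\sigma\prec\Ind_{H_\nu}^{G_\nu}\omega$ contains $\tau$ and has $c(\sigma)\ge|\lambda_\tau|^2$.

By Proposition~\ref{prop:levi}(b), $\Ind_P^G(\sigma\otimes e^{i\nu})\prec\lambda_X$. This representation is therefore tempered, and so is $\sigma$, by Lemma~\ref{lem:descent}. Lemma~\ref{lem:vogan} now gives $\sigma\cong\pi_\tau$.
\end{proof}

\section{Examples and non-examples}\label{sec:examples}

\subsection{Symmetric spaces}\label{sec:symmetric}

Let $x\in\fk\cap\fq$ and $\nu\in\fp\cap\fq$ commute. The element $ix$ defines a $\theta$-stable parabolic subalgebra $\fv_x$ of $\fg_\nu^\C$. Its Levi factor $\fl$ is the centralizer of $x+\nu$ in $\fg$.

Suppose that $X$ is symmetric and that $x+\nu$ is a regular element of a $\theta$-stable Cartan subspace of $\fq$. Then $[\fl,\fl]\subset\fh$. The involution defining $H$ carries $\fv_x+\fn^\C$ to the opposite parabolic subalgebra, so $\fg^\C=\fh^\C+\fv_x+\fn^\C$. Thus $(\nu,\fv_x)$ is adapted. If the Cartan subspace is compact, then $\fl\cap\fp\subset\fh$, and $\fv_x$ is discretely adapted. Theorem~\ref{thm:discrete} then gives those discrete series of \cite{FJ80} whose parameters are admissible.

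For well-tempered symmetric spaces our results are sharp. By \cite[\S\,5.2]{AHNS}, equality holds in Theorem~\ref{thm:discrete} for $\fv_x$, and every discrete series representation is of the form $\pi_\tau$ with $\tau^{K\cap H}\ne0$. For the rest of the support we have the following.

\begin{proposition}
If $X$ is a well-tempered symmetric space, then $\lambda_X$ is weakly equivalent to the direct sum of the $\mathbf M(\nu,\tau)$ over all distinguished $(\nu,\tau)$.
\end{proposition}

\begin{proof}
By \cite[\S\S\,2.5, 4.1 and 5.2]{AHNS}, the support consists of the constituents of representations $\Ind_{MAN}^G(\xi\otimes e^{i\nu})$ of the following kind. The group $MA$ is the centralizer of a subspace $\fa_\fq\subset\fp\cap\fq$, the parameter $\nu$ runs through $\fa_\fq$, and $\xi$ is an irreducible tempered representation of $M$ with real infinitesimal character. The lowest $(K\cap M)$-type $\tau$ of $\xi$ has a nonzero vector fixed by $K\cap M\cap H$.

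In particular $X$ is tempered, and Theorem~\ref{thm:tempered} gives one containment. For $\nu$ in a dense subset of $\fa_\fq$ we have $G_\nu=MA$, and the induced representation is $\mathbf M(\nu,\tau)$. The other containment follows by continuity of induction.
\end{proof}

\subsection{Generic elements of \texorpdfstring{$\fq$}{q}}

We return to an arbitrary reductive homogeneous space. The next statement shows that adapted pairs arise from the coadjoint orbits which the orbit method attaches to $X$ (compare \cite{HO}).

\begin{proposition}\label{prop:generic}
Let $x\in\fk\cap\fq$ and $\nu\in\fp\cap\fq$ commute. Suppose that the centralizer $\fl$ of $\xi=x+\nu$ in $\fg$ has the least dimension among centralizers of elements of $\fq$. Then $(\nu,\fv_x)$ is adapted to $H$. If $\nu=0$ and the centre of $\fl$ lies in $\fk$, then $\fv_x$ is discretely adapted.
\end{proposition}

\begin{proof}
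Put $\fd=[\fl,\fl]$, and let $\eta\in\fq$. For small $s$, the inverse function theorem gives
\[
\xi+s\eta=\Ad(e^{Z_s})(\xi+\zeta_s),
\]
with $Z_s\in\fl^\perp$ and $\zeta_s\in\fl$ smooth in $s$ and zero at $s=0$. The centralizer of $\xi+\zeta_s$ is contained in $\fl$. By minimality it equals $\fl$, so $\zeta_s$ is central in $\fl$. Differentiating at $s=0$ gives $\eta=[\dot Z,\xi]+\dot\zeta$, which is orthogonal to $\fd$. As $\eta$ was arbitrary, $\fd\subset\fh$.

This argument used only that $\xi\in\fq$ is semisimple with a centralizer of least dimension. It therefore applies to $\xi+s\eta$, and gives $\Ad(e^{Z_s})\fd\subset\fh$. Hence $[\dot Z,\fd]\subset\fh$. For $Y\in\fd\cap\fp$ we obtain
\[
[Y,\eta]=[[Y,\dot Z],\xi]\in[\fh,\xi].
\]
So $Y$ acts trivially on $\fq/[\fh,\xi]$. Since $[\fh,\xi]\cong\fh/(\fh\cap\fl)$ and $\fd\subset\fh$, it follows that $r_\fq=r_\fh-r_\fl$ at $Y$.

Put $\fv'=\fv_x+\fn^\C$. Lemma~\ref{lem:moment}, applied to $\nu$ and then to $ix$, gives $\fh^\C\cap\fv'=(\fh\cap\fl)^\C$. Thus, at $Y$,
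\[
r_{\fg^\C/(\fh^\C+\fv')}=\tfrac12(r_\fg-r_\fl)-(r_\fh-r_\fl)=\tfrac12(r_\fq-r_\fh+r_\fl)=0 .
\]
This proves \eqref{eq:adapted}. Under the last hypothesis of the proposition, $\fl\cap\fp=\fd\cap\fp$.
\end{proof}

\subsection{Two examples}

\begin{example}
Let $G=\mathrm U(p,q)$, let $2a<p$ and $2b<q$, and let
\[
H=\mathrm U(p-a,q-b)\times H',
\]
where $H'$ is any closed $\theta$-stable subgroup of $\mathrm U(a,b)$ with finitely many components. For $H'=\mathrm U(a,b)$ the space is symmetric and has a compact Cartan subspace. Let $\fv_x$ be the parabolic subalgebra which \S\,\ref{sec:symmetric} attaches to that case. Then
\[
\fl\cong\fu(1)^{2a+2b}\oplus\fu(p-2a,q-2b).
\]
The subspace $\fl\cap\fp$ lies in $\fu(p-a,q-b)$ and commutes with $\fu(a,b)$. So $\fv_x$ remains discretely adapted for every $H'$, and Theorem~\ref{thm:discrete} applies to all these spaces. The resulting discrete series representations are not tempered, because $[\fl,\fl]$ is not compact.
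\end{example}

\begin{example}\label{ex:limit}
Let $G=\mathrm{SL}(2,\R)\times\mathrm{SL}(2,\R)$, and let $H$ be the diagonal copy of $\mathrm{SO}(2)$. Consider the discrete series representation of $G$ whose lowest $K$-type has weight $(k,-l)$, with $k,l\ge2$. It has $H$-fixed vectors, so it embeds in $L^2(G/H)$. But its lowest $K$-type is fixed by $H$ only if $k=l$. The inequality in Theorem~\ref{thm:discrete} can therefore be strict.
\end{example}

\end{document}
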